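\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Bishop-Skoda type extension of vector bundles]
{Bishop-Skoda type extension and prolongation of Griffiths semi-positive vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

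\begin{abstract}
We prove that a Griffiths semi-positive Hermitian vector bundle on the complement of an analytic hypersurface extends, together with its metric, to a coherent sheaf if and only if its first Chern form has locally finite mass. Singular metrics are allowed, under a sharp condition on Lelong numbers. As applications, we obtain the coherence of the Simpson-Mochizuki prolongation under a one-sided curvature bound, a criterion for algebraicity, and the exact condition for the coherence of $L^2$-sheaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a complex manifold $X$ of dimension $n$, a nowhere dense analytic subset $A\subset X$, and a holomorphic vector bundle $E$ of rank $r$ on $U=X\setminus A$. The irreducible components of $A$ of codimension one are denoted by $A_i$, $i\in I$. In general $E$ has no coherent extension to $X$ (see \cite{Ser66}), and it is a classical problem to detect the existence of an extension from the curvature of a Hermitian metric. For analytic sets and for closed positive currents, the corresponding problem is settled by the theorems of Bishop \cite{Bis64} and Skoda \cite{Sko82}: they extend across $A$ exactly when their mass is locally finite.

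Two kinds of results are known on the extension of vector bundles across hypersurfaces. In the first, $A$ has normal crossings and the metric is \emph{acceptable}, that is, its curvature is bounded from both sides by the Poincar\'e metric. Then the sections of a given order of growth form a locally free sheaf on $X$. This theory is due to Cornalba and Griffiths \cite{CG75}, Simpson \cite{Sim88,Sim90} and Mochizuki \cite{Moc11} (see also \cite{FFO26}). In the second, the metric is smooth and Nakano semi-positive, and the Hermitian bundle is assumed to extend already across some point of each $A_i$. This Thullen type theorem was announced by Siu \cite{Siu72}, after work of Shiffman \cite{Shi72} on line bundles. It was recently proved in all dimensions, for smooth hypersurfaces, by Del\'ecluse and Ivashkovych \cite{DI26}.

A criterion in terms of the curvature current alone is available for line bundles (cf.\ \cite{Sch15}). To our knowledge, the analogue of the Bishop-Skoda theorem has remained open in higher rank. In this paper we prove it, and we find that only the trace of the curvature matters. For a Griffiths semi-positive singular Hermitian metric $h$ on $E$ (see Definition \ref{def:pos}), the first Chern current $c_1(E,h)$ is closed and positive on $U$. We consider the condition
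\begin{equation}\tag{L}\label{L}
\operatorname{codim}\,\{x\in U\mid \nu(c_1(E,h),x)\geq1\}\geq2
\end{equation}
on its Lelong numbers. It holds for every smooth or locally bounded metric.

\begin{theorem}\label{thm:main}
Let $h$ be a Griffiths semi-positive singular Hermitian metric on $E$ satisfying \eqref{L}. Then the following are equivalent.
\begin{itemize}
\item[$(a)$] The current $c_1(E,h)$ has finite mass near every point of $A$.
\item[$(b)$] The sheaf $\cO(E)$ extends to a reflexive coherent sheaf on $X$, and $h$ extends to a Griffiths semi-positive singular Hermitian metric on this sheaf.
\item[$(c)$] The holomorphic sections of $E^*$ whose norm is locally bounded on $X$ form a coherent sheaf on $X$.
\end{itemize}
In this case, the dual $\cF$ of the sheaf in $(c)$ is the smallest extension as in $(b)$.
\end{theorem}

The number $1$ in \eqref{L} is sharp. There is a semi-positive bundle of rank two on $\C^2\setminus\{0\}$ whose first Chern current is the current of integration over a line, and which has no coherent extension (Example \ref{ex:lelong}).

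Theorem \ref{thm:main} is derived from a statement about all orders of growth, which does not need \eqref{L}. Let $f_i$ denote local reduced equations of $A_i$. For $a=(a_i)\in\mathbb{R}^I$ and an open set $V\subset X$, we set
\[
\sP_a(h)(V)=\Bigl\{\xi \Bigm| \begin{array}{l}\xi\text{ is a meromorphic section of $E^*$ on }V\setminus A,\\ |\xi|_{h^*}\prod_i|f_i|^{a_i}\text{ is locally bounded on }V\end{array}\Bigr\}.
\]
Under \eqref{L} these sections are holomorphic on $V\setminus A$ (Lemma \ref{lem:L}), so that $\sP_0(h)$ is the sheaf in $(c)$.

\begin{theorem}\label{thm:prolong}
Let $h$ be a Griffiths semi-positive singular Hermitian metric on $E$ such that $c_1(E,h)$ has finite mass near every point of $A$. Then $\sP_a(h)$ is a reflexive coherent sheaf of rank $r$ on $X$ for every $a\in\mathbb{R}^I$.
\end{theorem}

The jumps of this filtration along $A_i$ define \emph{weights} $\alpha_{i1},\ldots,\alpha_{ir}\in[0,1)$ (see Definition \ref{def:weights}). They account for all the curvature that the extended metric puts on $A$.

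\begin{theorem}\label{thm:CW}
Under the equivalent conditions of Theorem \ref{thm:main}, let $T$ be the extension of $c_1(E,h)$ by zero. Then
\[
c_1(\cF,h)=T+\sum_{i\in I}(\alpha_{i1}+\cdots+\alpha_{ir})[A_i].
\]
In particular, $T$ represents the parabolic first Chern class $c_1(\cF)-\sum_{i,k}\alpha_{ik}[A_i]$.
\end{theorem}

Both of the earlier theories are strengthened as follows. Suppose first that $A$ is a simple normal crossing divisor and $h$ is smooth. The Simpson-Mochizuki prolongation ${}_aE$ is the sheaf of holomorphic sections $s$ of $E$ such that locally $|s|_h=O(\prod|f_i|^{-a_i-\varepsilon})$ for all $\varepsilon>0$. Let $\omega_P$ denote the local Poincar\'e metrics, and let $\omega$ be a Hermitian metric on $X$.

\begin{corollary}\label{cor:acc}
In this situation, assume only the upper bound $i\Theta_{E,h}\leq C\omega_P\otimes\mathrm{id}_E$ in the sense of Griffiths, locally on $X$. Then all the sheaves ${}_aE$ are coherent if and only if $c_1(E,h)\wedge\omega^{n-1}$ is locally integrable on $X$. In this case they are reflexive.
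\end{corollary}

Local freeness, which holds in the acceptable case, can fail under a one-sided bound (Example \ref{ex:free}).

\begin{corollary}\label{cor:thullen}
Condition $(a)$ of Theorem \ref{thm:main} holds as soon as the mass is finite near one point of each $A_i$. In particular, let $G\supset U$ be an open subset of $X$ meeting every $A_i$. Then every vector bundle on $G$ with a Griffiths semi-positive singular Hermitian metric satisfying \eqref{L} on $G$ extends to a reflexive coherent sheaf on $X$.
\end{corollary}

Compared with \cite{DI26}, Griffiths semi-positivity replaces Nakano semi-positivity, and both the metric and $A$ may be singular. On quasi-projective manifolds, we get the counterpart for vector bundles of the algebraicity of analytic sets of finite volume.

\begin{theorem}\label{thm:alg}
Let $X$ be projective, $\omega$ be a K\"ahler metric on $X$, and $A$ be a divisor. Then $E$ is the analytification of an algebraic vector bundle on $U$ if and only if it has a smooth Hermitian metric $h$ such that
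\[
i\Theta_{E,h}\geq-C\omega\otimes\mathrm{id}_E\ \text{ in the sense of Griffiths},\qquad \int_Uc_1(E,h)\wedge\omega^{n-1}<+\infty
\]
for some constant $C$. Each such metric determines an algebraic structure on $E$. For these structures, every holomorphic morphism whose norm has polynomial growth along $A$ is algebraic.
\end{theorem}

Finally, let $\sE_X(h)$ be the sheaf on $X$ of holomorphic sections $s$ of $E$ such that $|s|^2_h$ is locally integrable on $X$. Shentu and Zhao \cite{SZ21} proved its coherence, and Koll\'ar type theorems for $K_X\otimes\sE_X(h)$, when $h$ is Nakano semi-positive and \emph{tame}. Tameness asks for local embeddings of $E$ into bundles which extend across $A$, with a polynomial lower bound for the metric. We show that such embeddings are necessary for coherence, and that their existence can be read from the first Chern form.

\begin{theorem}\label{thm:L2}
Let $h$ be a smooth Nakano semi-positive metric on $E$. Then the following are equivalent.
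\begin{itemize}
\item[$(a)$] The form $c_1(E,h)$ has finite mass near every point of $A$.
\item[$(b)$] Every point of $X$ has a neighborhood $V$ and a fiberwise injective holomorphic map $E|_{V\setminus A}\to(V\setminus A)\times\C^q$ of vector bundles with bounded operator norm.
\item[$(c)$] The sheaf $\sE_X(h)$ is coherent.
\end{itemize}
In this case $\sE_X(h)^{**}=\cF$.
\end{theorem}

The construction of sections by $L^2$-estimates is common to \cite{Siu72,CG75,Sim88,DI26}. Without an upper bound for the curvature, however, an $L^2$-section of $E$ satisfies no pointwise estimate. We pass instead to the cofactors of $r$ such sections. They take values in a twist of the semi-negative bundle $E^*$, where the submean inequality is available, and finiteness of the mass lets us remove the twist. This is done in \S3. The weights are studied in \S4, the applications are proved in \S5, and \S6 contains examples.

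\section{Singular Hermitian metrics and $L^2$-extension}

In this section, we collect the known results on which the proofs depend. We write $dd^c=\frac{i}{\pi}\partial\overline\partial$, and psh stands for plurisubharmonic. Lelong numbers are normalized by $\nu(\log|z|,0)=1$.

\subsection{Positivity and Lelong numbers}

\begin{definition}[{cf.\ \cite{BP08,Rau15}}]\label{def:pos}
A \emph{Griffiths semi-positive singular Hermitian metric} $h$ on $E$ is given by its dual $h^*$. This is a family of semi-definite Hermitian forms on the fibers of $E^*$, positive definite almost everywhere, such that $\log|\xi|_{h^*}$ is psh for every local holomorphic section $\xi\not\equiv0$ of $E^*$. A metric on a reflexive sheaf means a metric on its locally free locus.
\end{definition}

By convolution, $h^*$ is locally a decreasing limit of smooth Griffiths semi-negative metrics (see \cite{BP08,Rau15}). Hence determinants and tensor products of semi-positive metrics are semi-positive, and $|\xi|^2_{h^*}$ is a psh function on the total space of $E^*$. We define
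\[
c_1(E,h)=dd^c\log|\xi_1\wedge\cdots\wedge\xi_r|_{\det h^*},
\]
where $(\xi_j)$ is a local holomorphic frame of $E^*$. Note that $h^*$ is locally bounded above, so $h$ is locally bounded below. We omit the metric from the notation for norms when it is induced by $h$.

For a psh function $u$, put $Z(u)=\{x\mid\nu(u,x)\geq1\}$. For an irreducible hypersurface $D$, put $\nu(u,D)=\inf_{x\in D}\nu(u,x)$.

\begin{lemma}[{cf.\ \cite{Sko72}, \cite{Siu74}, \cite{Dem}}]\label{lem:psh}
Let $u$ be a psh function on a complex manifold.
\begin{itemize}
\item[$(a)$] The set $Z(u)$ is analytic, and $e^{-2u}$ is locally integrable outside $Z(u)$.
\item[$(b)$] We have $\nu(u,x)=\nu(u,D)$ for almost all $x\in D$. If $g$ is a reduced equation of $D$, then $u-t\log|g|$ is locally bounded above if and only if $t\leq\nu(u,D)$.
\item[$(c)$] A psh function extends across a nowhere dense analytic set near which it is locally bounded above. A holomorphic function extends across such a set if it is locally square integrable near it. Both conditions are automatic in codimension at least two.
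\end{itemize}
\end{lemma}

\begin{theorem}[{cf.\ \cite{Sko82}, \cite{Siu74}}]\label{thm:currents}
Let $\Omega\subset\C^n$ be open and $S\subset\Omega$ be a nowhere dense analytic subset.
\begin{itemize}
\item[$(a)$] If a closed positive $(1,1)$-current on $\Omega\setminus S$ has finite mass near every point of $S$, then its extension by zero is closed.
\item[$(b)$] If an open set $G$ with $\Omega\setminus S\subset G\subset\Omega$ meets every component of $S$ of codimension one, then every closed positive $(1,1)$-current on $G$ extends to a closed positive current on $\Omega$.
\end{itemize}
\end{theorem}

\subsection{$L^2$-extension from a point}

We use the following form of the Ohsawa-Takegoshi theorem \cite{OT87}.

\begin{theorem}[{cf.\ \cite{Ohs88}}]\label{thm:OT}
Let $Y$ be a Stein manifold, $\Phi$ be a psh function on $Y$, and $F$ be a vector bundle on $Y$ with a smooth Nakano semi-positive metric. Let $p:Y\to\C^n$ be a holomorphic submersion with $|p|\leq R$, and put $Y_0=p^{-1}(0)$. Let $\beta$ be an $F$-valued holomorphic form of top degree on $Y_0$ with $\int_{Y_0}|\beta|^2e^{-\Phi}<+\infty$. Then there is an $F$-valued holomorphic form $\widetilde\beta$ of top degree on $Y$ which equals $\beta\wedge dp_1\wedge\cdots\wedge dp_n$ along $Y_0$ and satisfies
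\[
\int_Y|\widetilde\beta|^2e^{-\Phi}\leq C(n,R)\int_{Y_0}|\beta|^2e^{-\Phi}.
\]
\end{theorem}

The next proposition is a singular form of the Demailly-Skoda theorem \cite{DS80} (cf.\ \cite{Ina22}). We include a proof by fiber integration, in the spirit of \cite{Ber09}.

\begin{proposition}\label{prop:point}
Let $W\subset\C^n$ be a bounded pseudoconvex domain. Let $F$ be a vector bundle on $W$ with a Griffiths semi-positive singular Hermitian metric $h$, and $N$ be a line bundle on $W$ with a smooth flat metric. If $h^*$ is positive definite at $y\in W$, then every $e\in(F\otimes\det F\otimes N)_y$ is the value of a holomorphic section $s$ on $W$ with
\[
\int_W|s|^2dV\leq C|e|^2.
\]
Here $C$ depends only on $n$ and the diameter of $W$.
\end{proposition}

\begin{proof}
Let $k$ be the rank of $F$. The total space $Y$ of $F^*$ is Stein, and $\Phi(\xi)=|\xi|^2$ is psh on $Y$. A local frame $(e_j)$ of $F$ gives fiber coordinates $\zeta_j=\langle\xi,e_j\rangle$. To a section $s=\sum_je_j\otimes(e_1\wedge\cdots\wedge e_k)\otimes s_j$, where the $s_j$ take values in $N$, we associate the relative form
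\[
\beta_s=\Bigl(\sum_js_j\zeta_j\Bigr)d\zeta_1\wedge\cdots\wedge d\zeta_k .
\]
It does not depend on the frame. At a point $z$ where $h^*$ is positive definite, computing in an orthonormal frame gives
\[
\int_{F_z^*}|\beta_s|^2e^{-\Phi}=c_k|s(z)|^2,
\]
with a constant $c_k>0$ depending only on $k$.

We extend $\beta_e$ from the fiber over $y$ by Theorem \ref{thm:OT}, with $p=z-y$ and with values in the pull-back of $N$. The rotations $R_\theta(\xi)=e^{i\theta}\xi$ preserve $\Phi$. Hence the average of $e^{-i(k+1)\theta}R_\theta^*\widetilde\beta$ over $\theta$ is again an extension, and its norm is not larger. Its coefficient is linear on the fibers, so it equals $\beta_s\wedge dz_1\wedge\cdots\wedge dz_n$ for a section $s$ with the required properties.
\end{proof}

\section{Coherence of the prolongation}

In this section, we prove Theorems \ref{thm:prolong} and \ref{thm:main}. The metric $h$ is always a Griffiths semi-positive singular Hermitian metric on $E$. In \S3.1 and \S3.2 we assume that $c_1(E,h)$ has finite mass near every point of $A$, and we work near a fixed point $x\in X$.

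\subsection{Bounded sections of the dual bundle}

\begin{proposition}\label{prop:frame}
There are a coordinate ball $B_1$ centered at $x$ and holomorphic sections $\xi_1,\ldots,\xi_r$ of $E^*$ on $B_1\setminus A$ such that $|\xi_j|\leq1$ and $\xi_1\wedge\cdots\wedge\xi_r\not\equiv0$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:currents}$(a)$, on a small ball $B_0$ centered at $x$ there is a psh function $\varphi\leq0$ with $dd^c\varphi=c_1(E,h)$ on $B_0\setminus A$. Thus $|\cdot|e^{-\varphi}$ agrees almost everywhere with a smooth flat norm on $\det E^*$ over $B_0\setminus A$. Let $|\cdot|_0$ be the induced flat norm on $(\det E^*)^{\otimes r}$. Since $\varphi\leq0$, we have $|\cdot|\leq|\cdot|_0$ almost everywhere.

Choose a holomorphic function $f\not\equiv0$ on $B_0$ vanishing on $A\cap B_0$. The domain $W=B_0\setminus\{f=0\}$ is pseudoconvex. Fix $y\in W$ at which $h^*$ is positive definite. By Proposition \ref{prop:point}, there are $L^2$-sections $s_1,\ldots,s_r$ of $E\otimes\det E$ on $W$ which form a basis at $y$. By the same proposition with $F$ the trivial line bundle, there is a section $\tau$ of $(\det E^*)^{\otimes r}$ with $\tau(y)\neq0$ and $|\tau|_0\in L^2(W)$. All these sections extend holomorphically to $B_0\setminus A$, because the metrics are locally bounded below there.

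There is a natural isomorphism
\[
\Lambda^{r-1}(E\otimes\det E)\cong E^*\otimes(\det E)^{\otimes r},
\]
which is isometric wherever $h^*$ is positive definite. Therefore
\[
\eta_j=(s_1\wedge\cdots\wedge\widehat{s_j}\wedge\cdots\wedge s_r)\otimes\tau,\qquad 1\leq j\leq r,
\]
are holomorphic sections of $E^*$ on $B_0\setminus A$. They form a basis at $y$, and almost everywhere
\[
|\eta_j|\leq|\tau|_0\prod_{k\neq j}|s_k|.
\]
The right-hand side is a product of $r$ functions in $L^2(W)$. By H\"older's inequality, the psh function $|\eta_j|^{2/r}$ is integrable on $W$.

Let $B_1\Subset B_0$ be a concentric ball. There is $c>0$ such that, for every $z\in B_1\cap W$, the ball of radius $c|f(z)|$ around $z$ lies in $W$. The submean inequality on this ball gives
\[
|\eta_j(z)|^{2/r}\leq C|f(z)|^{-2n}.
\]
Hence the psh function $|f^{nr}\eta_j|$ is bounded almost everywhere on $B_1\setminus A$, and so it is bounded everywhere there. We take for $\xi_j$ a small constant multiple of $f^{nr}\eta_j$.
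\end{proof}

\subsection{Duality between growth and square integrability}

We now describe $\sP_a=\sP_a(h)$ by means of a Bergman space. The use of $L^2$-extension to recover Lelong numbers goes back to Demailly \cite{Dem92}. For bundles over a disc, see Berndtsson \cite{Ber20}.

With the sections of Proposition \ref{prop:frame}, the function
\[
u=\log|\xi_1\wedge\cdots\wedge\xi_r|\leq0
\]
extends to a psh function on $B_1$. Choose a hypersurface $H\subset B_1$ containing $A\cap B_1$ and $Z(u)$, and a ball $B\Subset B_1$ centered at $x$. Let $H_1,\ldots,H_k$ be the irreducible components of $H$ that meet $\overline B$, with reduced equations $g_1,\ldots,g_k\in\cO(B_1)$. Put $b_j=a_i$ if $H_j\subset A_i$, and $b_j=0$ if $H_j\not\subset A$. We set
\[
g=\prod_jg_j,\qquad\rho=\prod_j|g_j|^{b_j},\qquad\nu_j=\nu(u,H_j),\qquad u_0=u-\sum_j\nu_j\log|g_j|.
\]
Over $B$, a meromorphic section $\xi$ belongs to $\sP_a$ exactly when $\rho|\xi|$ is locally bounded. By Lemma \ref{lem:psh}, the function $u_0$ is psh on $B_1$ and $\nu(u_0,H_j)=0$ for all $j$. Since $Z(u_0)\subset Z(u)\subset H$, the analytic set $Z(u_0)\cap B$ has codimension at least two.

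Let $W=B\setminus H$, and let $\cH$ be the Hilbert space of holomorphic sections $s$ of $E$ on $W$ with
\[
\|s\|^2=\int_W|s|^2\rho^{-2}e^{-2u_0}dV<+\infty.
\]
Convergence in $\cH$ implies locally uniform convergence on $W$. The zeros of $\xi_1\wedge\cdots\wedge\xi_r$ lie in $Z(u)$. So $\det E$ has on $W$ a holomorphic frame of norm $e^{-u}$. Moreover
\[
\rho^{-2}e^{-2u_0}=e^{-2u}\prod_j|g_j|^{2\nu_j-2b_j},
\]
and the last product is a flat metric on the trivial line bundle over $W$. By Proposition \ref{prop:point}, if $u(y)>-\infty$, then every unit vector of $E_y$ is the value of some $s\in\cH$ with $\|s\|\leq C\rho(y)^{-1}e^{-u_0(y)}$. It follows that
\begin{equation}\label{eq:dual}
\rho(y)e^{u_0(y)}|\xi|\leq C\sup_{\|s\|\leq1}|\langle\xi,s(y)\rangle|\qquad\text{for all }y\in W,\ \xi\in E_y^*.
\end{equation}

Let $\cL=\bigoplus_j\cO_B\,\xi_j$, and fix an integer $m\geq0$ with $m\geq|b_j|+\nu_j$ for all $j$.

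\begin{proposition}\label{prop:duality}
With this notation, the following hold over $B$.
\begin{itemize}
\item[$(a)$] We have $g^m\cL\subset\sP_a\subset g^{-m}\cL$.
\item[$(b)$] Let $V\subset B$ be open, $l\geq0$ be an integer, and $\xi\in g^{-l}\cL(V)$. Then $\xi\in\sP_a(V)$ if and only if $\langle\xi,s\rangle$ extends holomorphically to $V$ for every $s\in\cH$.
\end{itemize}
\end{proposition}

\begin{proof}
$(a)$ The first inclusion is clear. Let $\xi\in\sP_a(V)$, and write $\xi=\sum c_j\xi_j$ with $c_j$ meromorphic on $V\setminus A$. By Cramer's rule and Hadamard's inequality,
\[
|c_j|e^u\leq|\xi|\prod_{j'\neq j}|\xi_{j'}|\leq|\xi|.
\]
Hence $|g^mc_j|\leq Ce^{-u_0}$ almost everywhere, locally on $V$. By Lemma \ref{lem:psh}$(a)$, the function $g^mc_j$ is locally square integrable on $V\setminus Z(u_0)$. By Lemma \ref{lem:psh}$(c)$, it extends holomorphically across its poles and across $A$ in $V\setminus Z(u_0)$, and then across $Z(u_0)$.

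$(b)$ If $\xi\in\sP_a(V)$, then locally on $V$ we have
\[
|\langle\xi,s\rangle|\leq C\rho^{-1}|s|\leq C'\rho^{-1}e^{-u_0}|s|.
\]
Thus $\langle\xi,s\rangle$ is locally square integrable, and it extends across $H$.

For the converse, we may assume that $V$ is connected and $\xi\neq0$. The linear map $\cH\to\cO(V)$, $s\mapsto\langle\xi,s\rangle$, has a closed graph, so it is continuous. By \eqref{eq:dual}, the function $\rho e^{u_0}|\xi|$ is locally bounded on $V$.

It remains to remove the factor $e^{u_0}$. Since $g^l\xi\in\cL(V)$, the function $w=\log|g^l\xi|$ extends to a psh function on $V$. We have shown that
\[
w+u_0-\sum_j(l-b_j)\log|g_j|
\]
is locally bounded above. So $\nu(w+u_0,D)\geq l-b_j$ for every component $D$ of $H_j\cap V$. As $\nu(u_0,D)=0$, we get $\nu(w,D)\geq l-b_j$. By Lemma \ref{lem:psh}$(b)$, applied to one component after another, the function $w-\sum_j(l-b_j)\log|g_j|=\log(\rho|\xi|)$ is locally bounded above.
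\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prolong}]
By Proposition \ref{prop:duality}, each $s\in\cH$ defines a vector
\[
\lambda(s)=(\langle g^m\xi_1,s\rangle,\ldots,\langle g^m\xi_r,s\rangle)\in\cO(B)^r.
\]
By the strong Noetherian property of coherent sheaves, the subsheaf of $\cO_B^r$ generated by $\lambda(\cH)$ is generated on a neighborhood of $x$ by finitely many elements $\lambda(s_1),\ldots,\lambda(s_q)$. On this neighborhood, Proposition \ref{prop:duality} identifies $\sP_a$ with the kernel of
\[
g^{-m}\cL\longrightarrow(g^{-2m}\cO/\cO)^q,\qquad\xi\longmapsto(\langle\xi,s_1\rangle,\ldots,\langle\xi,s_q\rangle).
\]
Hence $\sP_a$ is coherent. It is torsion-free of rank $r$ by Proposition \ref{prop:duality}$(a)$. Its sections extend across analytic sets of codimension at least two, because this is true for their coefficients and for the functions $\langle\xi,s\rangle$. Therefore it is reflexive.
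\end{proof}

\subsection{Extension of the bundle and of the metric}

\begin{lemma}\label{lem:L}
Suppose that $(E,h)$ is defined, semi-positive and satisfies \eqref{L} on an open set $G$ with $U\subset G\subset X$. Then $\sP_0(h|_U)=\cO(E^*)$ on $G$.
\end{lemma}

\begin{proof}
Holomorphic sections of $E^*$ have locally bounded norm on $G$. Conversely, let $(e_j)$ be a holomorphic frame of $E^*$ near a point of $G$, and put $\psi=\log|e_1\wedge\cdots\wedge e_r|$. For a section $\sum c_je_j$ of $\sP_0$, Cramer's rule gives $|c_j|\leq Ce^{-\psi}$ locally. By \eqref{L}, the set $Z(\psi)$ has codimension at least two. So $c_j$ is holomorphic by Lemma \ref{lem:psh}$(a)$ and $(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:L}, the sheaf in $(c)$ is $\sP_0$. Thus $(a)\Rightarrow(c)$ follows from Theorem \ref{thm:prolong}.

Next we show $(c)\Rightarrow(a)$. On a small ball around a point of $A$, the coherent sheaf $\sP_0$ has $r$ generically independent sections $\xi_j$. The function $u=\log|\xi_1\wedge\cdots\wedge\xi_r|$ is locally bounded above, so it is psh on the whole ball. Outside $A$ we have $dd^cu\geq c_1(E,h)$, which gives $(a)$.

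Assume $(a)$, and put $\cF=\sP_0^*$. Then $\cF$ is reflexive, $\cF^*=\sP_0$ and $\cF|_U=\cO(E)$. For every local section $\xi\neq0$ of $\sP_0$, the functions $\log|\xi|$ and $|\xi|^2$ extend to psh functions. The value of the latter at a point is the limit of its averages over small balls. In a local frame of $\sP_0$, the matrix of $h^*$ is locally bounded, and by polarization its averages converge at every point. The limit matrices are semi-definite Hermitian forms, and they induce the extended norms on all local sections. This proves $(b)$.

Finally, let $\cF'$ be any extension as in $(b)$. For a local section $\xi\neq0$ of $\cF'^*$, the function $\log|\xi|$ is psh outside an analytic set of codimension at least two. Hence it is locally bounded above, and $\cF'^*\subset\sP_0$. In particular $\sP_0$ locally has $r$ generically independent sections, and $(a)$ follows as before. Dualizing the inclusion gives $\cF\subset\cF'$.
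\end{proof}

\section{Weights and the first Chern current}

In this section, we prove Theorem \ref{thm:CW}. We start with any metric $h$ as in Theorem \ref{thm:prolong}.

Let $x\in A_i$ be a smooth point of $A$, and choose coordinates $(z,z')$ centered at $x$ with $A=\{z=0\}$. Let $R$ be the localization of $\cO_{X,x}$ at the prime ideal $(z)$. It is a discrete valuation ring, with valuation $\ord$ and fraction field $K$. Put
\[
\Lambda=\sP_{0,x}\otimes R,\qquad\cV=\sP_{0,x}\otimes K.
\]
For $\xi\in\sP_{0,x}$ and $0\neq f\in\cO_{X,x}$, we define
\[
v(\xi/f)=\nu(\log|\xi|,A)-\ord f,
\]
with $v(0)=+\infty$. We define $v$ on $\det\cV$ in the same way. By Lemma \ref{lem:psh}$(b)$,
\[
v(f\xi)=\ord f+v(\xi),\qquad v(\xi+\eta)\geq\min\{v(\xi),v(\eta)\},
\]
and $\sP_{a,x}\otimes R=\{v\geq-a_i\}$. In particular $\Lambda=\{v\geq0\}$ and $z\Lambda=\{v\geq1\}$. The spaces $\{v\geq t\}/z\Lambda$, for $0\leq t\leq1$, form a decreasing, left-continuous filtration of the $r$-dimensional vector space $\Lambda/z\Lambda$.

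\begin{definition}\label{def:weights}
The \emph{weights} of $h$ along $A_i$ are the numbers $\alpha_k=\alpha_{ik}\in[0,1)$, $1\leq k\leq r$, such that
\[
\dim\,\{v\geq t\}/z\Lambda=\#\{k\mid\alpha_k\geq t\}\qquad\text{for }0\leq t\leq1.
\]
\end{definition}

The left-hand side is the generic rank on $A_i$ of the coherent sheaf $\sP_{-t\delta_i}/\sP_{-\delta_i}$, where $\delta_i\in\mathbb{R}^I$ is the $i$-th unit vector. So the weights do not depend on $x$.

By lifting a basis of $\Lambda/z\Lambda$ adapted to the filtration, we obtain a basis $e=(e_1,\ldots,e_r)$ of $\Lambda$ with
\begin{equation}\label{eq:adapted}
v\Bigl(\sum_kf_ke_k\Bigr)=\min_k(\ord f_k+\alpha_k),\qquad f_k\in K.
\end{equation}
Indeed, we may scale so that $\min_k\ord f_k=0$, and then both sides give the position in the filtration of the class of $\sum f_ke_k$.

The \emph{defect} of a basis $\xi=(\xi_1,\ldots,\xi_r)$ of $\cV$ is
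\[
d(\xi)=v(\xi_1\wedge\cdots\wedge\xi_r)-\sum_jv(\xi_j).
\]
It is non-negative by Hadamard's inequality, and it does not change when the $\xi_j$ are multiplied by non-zero scalars. If $\xi_j=\sum_kf_{jk}e_k$, then $\ord f_{jk}\geq v(\xi_j)-\alpha_k$ by \eqref{eq:adapted}. Expanding the determinant gives $\ord\det(f_{jk})\geq\sum_jv(\xi_j)-\sum_k\alpha_k$, that is,
\begin{equation}\label{eq:min}
0\leq d(e)\leq d(\xi)\qquad\text{for every basis }\xi.
\end{equation}

\begin{lemma}\label{lem:defect}
The space $\cV$ has a basis of defect less than $r$.
\end{lemma}

\begin{proof}
We use the space $\cH$ of \S3.2 with $a=0$. By the proof of Theorem \ref{thm:prolong}, its elements generate a finitely generated $R$-submodule $M$ of $\cV^*$. This module has rank $r$ by \eqref{eq:dual}. Hence it is free, with a basis $s_1,\ldots,s_r\in\cH$.

The dual module of $M$ is $\Lambda$. To see this, let $\xi\in\cV$ satisfy $\langle\xi,M\rangle\subset R$. After multiplication by an element of $\cO_{X,x}\setminus(z)$, it lies in some $z^{-l}\cL_x\subset g^{-l}\cL_x$, and it pairs holomorphically with the finitely many local generators used in the proof of Theorem \ref{thm:prolong}. So $\xi\in\Lambda$ by Proposition \ref{prop:duality}$(b)$. The other inclusion follows from the same proposition.

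Let $(\eta_j)$ be the basis of $\Lambda$ dual to $(s_j)$, and put $t=v(\eta_1\wedge\cdots\wedge\eta_r)$. Near a general point of $A$ close to $x$, we have almost everywhere
\[
|z|^{-2t/r}\leq C|\eta_1\wedge\cdots\wedge\eta_r|^{-2/r}=C|s_1\wedge\cdots\wedge s_r|^{2/r}\leq C\prod_j|s_j|^{2/r}.
\]
The last function is integrable, because $\rho=1$ and $u_0$ is bounded above on $B$. Thus $t<r$. Since $v(\eta_j)\geq0$, we get $d(\eta)<r$.
\end{proof}

This bound does not depend on the metric, so it can be improved by passing to ramified coverings.

\begin{proposition}\label{prop:zero}
We have $d(e)=0$, that is, $v(e_1\wedge\cdots\wedge e_r)=\alpha_1+\cdots+\alpha_r$.
\end{proposition}

\begin{proof}
Let $N\geq1$ and $\pi(w,z')=(w^N,z')$. If $\varphi$ is a local psh potential of the extension of $c_1(E,h)$, then $c_1(\pi^*E,\pi^*h)=dd^c(\varphi\circ\pi)$ outside $\{w=0\}$. So $\pi^*h$ also has finite mass. We denote the corresponding objects by $K'$, $\cV'$, $v'$ and $d'$. Bounded sections pull back to bounded sections, and both $\cV$ and $\cV'$ have dimension $r$. Hence
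\[
\cV'=\cV\otimes_KK'=\bigoplus_{l=0}^{N-1}w^l\pi^*\cV.
\]
By Lemma \ref{lem:psh}$(b)$, we have $v'\circ\pi^*=Nv$ on $\cV$ and on $\det\cV$.

By Lemma \ref{lem:defect}, there is a basis $\xi'$ of $\cV'$ with $d'(\xi')<r$. Write $\xi_j'=\sum_lw^l\pi^*\xi_{jl}$. The deck transformations of $\pi$ preserve $v'$, and each summand is a linear combination of translates of $\xi_j'$ with constant coefficients. Therefore
\[
v'(w^l\pi^*\xi_{jl})\geq v'(\xi_j')\qquad\text{for all }j,l.
\]
Now expand $\xi_1'\wedge\cdots\wedge\xi_r'$. For at least one choice of $l_1,\ldots,l_r$, we have
\[
v'\bigl(w^{l_1}\pi^*\xi_{1l_1}\wedge\cdots\wedge w^{l_r}\pi^*\xi_{rl_r}\bigr)\leq v'(\xi_1'\wedge\cdots\wedge\xi_r')<+\infty.
\]
Then $\xi=(\xi_{1l_1},\ldots,\xi_{rl_r})$ is a basis of $\cV$, and the last two inequalities give $Nd(\xi)\leq d'(\xi')<r$. By \eqref{eq:min}, $0\leq d(e)<r/N$ for every $N$.
\end{proof}

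\begin{proof}[Proof of Theorem \ref{thm:CW}]
The metric $\det h$ on the line bundle $\det\cF$ is semi-positive on the locally free locus of $\cF$, and hence on $X$ by Lemma \ref{lem:psh}$(c)$. Its curvature current is $c_1(\cF,h)$. The current $T$ is closed by Theorem \ref{thm:currents}$(a)$. So $c_1(\cF,h)-T$, which is the part of $c_1(\cF,h)$ carried by $A$, is closed and positive. By the support theorem and Siu's decomposition (see \cite[Chapter III]{Dem}), it equals $\sum_i\gamma_i[A_i]$, where $\gamma_i$ is the generic Lelong number of $c_1(\cF,h)$ along $A_i$. Since $e$ is a basis of $\Lambda=\cF^*_x\otimes R$, we have $\gamma_i=v(e_1\wedge\cdots\wedge e_r)$. Proposition \ref{prop:zero} completes the proof.
\end{proof}

\begin{corollary}
Let $h$ and $h'$ be metrics as in Theorem \ref{thm:prolong}, with weights $\alpha_k$ and $\alpha'_l$ along $A_i$. Then the weights of $h\otimes h'$ are the fractional parts of the numbers $\alpha_k+\alpha'_l$.
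\end{corollary}

\begin{proof}
The metric $h\otimes h'$ is semi-positive and has finite mass. Let $e$ and $e'$ be bases as in \eqref{eq:adapted}. We have $v(e_k\otimes e_l')=\alpha_k+\alpha_l'$, and by Proposition \ref{prop:zero} the basis $(e_k\otimes e'_l)$ has defect zero. For any basis $(\xi_j)$ of defect zero, Cramer's rule gives $v(\sum f_j\xi_j)\leq\ord f_k+v(\xi_k)$ for every $k$. Thus $v(\sum f_j\xi_j)=\min_j(\ord f_j+v(\xi_j))$, and the weights are the fractional parts of the $v(\xi_j)$.
\end{proof}

\section{Applications to extension, algebraicity and $L^2$-sheaves}

In this section, we prove the remaining statements of \S1.

\begin{proof}[Proof of Corollary \ref{cor:acc}]
We work on a polydisc of radius $1/2$ with $A=\{z_1\cdots z_k=0\}$. The function
\[
\psi=M\Bigl(|z|^2-\sum_{j\leq k}\log(-\log|z_j|)\Bigr)
\]
is psh on the polydisc, and $dd^c\psi$ is comparable to $M\omega_P$ outside $A$. For large $M$, the metric $h'=h^*e^{-2\psi}$ on $E^*$ is Griffiths semi-positive. Its first Chern form is $r\,dd^c\psi-c_1(E,h)$. This has locally finite mass if and only if $c_1(E,h)\wedge\omega^{n-1}$ is locally integrable. By Theorems \ref{thm:main} and \ref{thm:prolong}, it suffices to show that $\sP_a(h')={}_aE$.

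Since $e^{-\psi}=O(|z_1\cdots z_k|^{-\varepsilon})$ for all $\varepsilon>0$, we have $\sP_a(h')\subset{}_aE$. Conversely, let $s\neq0$ be a section of ${}_aE$. Then
\[
w=\log|s|_h+\psi+\sum_{j\leq k}(a_j+1)\log|z_j|
\]
extends to a psh function, with generic Lelong number at least $1-\varepsilon$ along each $\{z_j=0\}$ for all $\varepsilon>0$. By Lemma \ref{lem:psh}$(b)$, the function $w-\sum_{j\leq k}\log|z_j|$ is locally bounded above. This means that $s\in\sP_a(h')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thullen}]
Let $G'\subset X$ be the open set of points near which $c_1(E,h)$ has finite mass. By Theorem \ref{thm:currents}$(a)$, the current extends to $G'$. By Theorem \ref{thm:currents}$(b)$, applied in small charts, the intersection of $G'$ with the connected manifold $A_i\cap A_{\mathrm{reg}}$ is closed in it. This intersection is also open and non-empty. So $G'$ contains all these manifolds, and a second application of Theorem \ref{thm:currents}$(b)$ gives $G'=X$.

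If $(E,h)$ is defined on $G$, then $G\subset G'$. So $\sP_0(h|_U)$ is coherent and reflexive. By Lemma \ref{lem:L}, its dual restricts to $\cO(E)$ on $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Suppose that $h$ is given. Locally on $X$, there is a smooth function $\psi$ such that $he^{-2\psi}$ is Griffiths semi-positive, and this metric has finite mass. The factor $e^{-2\psi}$ does not change the sheaves $\sP_a$. Hence $\sP_0(h)$ is a coherent extension of $\cO(E^*)$ to $X$. It is algebraic by GAGA, and this defines the algebraic structure of $E$.

Let $\phi:(E_1,h_1)\to(E_2,h_2)$ be a holomorphic morphism whose norm is locally $O(|f|^{-N})$, where $f$ is an equation of $A$ and $N$ is a positive integer. Its transpose gives a morphism of coherent sheaves
\[
\sP_0(h_2)\longrightarrow\sP_0(h_1)\otimes\cO_X(NA).
\]
This morphism is algebraic by GAGA, and so is $\phi$.

Conversely, let $E$ be algebraic, and let $L$ be an ample line bundle on $X$ with a smooth metric. For large $m$, the bundle $E\otimes L^{\otimes m}$ is generated on $U$ by finitely many algebraic sections. The resulting quotient metric is Griffiths semi-positive. Its first Chern form is the pull-back of a Fubini-Study form by a rational map on $X$, so it has finite mass. Twisting by $L^{\otimes(-m)}$ gives the required metric on $E$.
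\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Let $B$ be a small coordinate ball in $X$. Choose $f\not\equiv0$ holomorphic on $B$ and vanishing on $A\cap B$, and put $W=B\setminus\{f=0\}$. Let $\cH$ be the Hilbert space of holomorphic $L^2$-sections of $E$ on $W$. These extend to $B\setminus A$, so they are sections of $\sE_X(h)$ over $B$.

$(a)\Rightarrow(b)$. By Theorem \ref{thm:main}, the sheaf $\sP_0$ has local generators $\xi_1,\ldots,\xi_q$. They generate $E^*$ outside $A$, and they are bounded on a smaller neighborhood. So $\iota=(\xi_1,\ldots,\xi_q)$ is a map as in $(b)$.

$(b)\Rightarrow(c)$. This is Nadel's argument \cite{Nad90}, as in \cite[Proposition 2.9]{SZ21}. Let $\iota$ be the map in $(b)$, defined over $B\setminus A$. By Lemma \ref{lem:psh}$(c)$, it identifies $\sE_X(h)|_B$ with a subsheaf of $\cO_B^q$. Let $\mathcal S\subset\sE_X(h)|_B$ be the coherent subsheaf generated by $\cH$.

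Take $y\in B$, a germ $s\in\sE_X(h)_y$, an integer $k\geq0$, and a cut-off function $\chi$ with small support which equals $1$ near $y$. H\"ormander's estimate for Nakano semi-positive bundles (see \cite[Chapter VIII]{Dem}), with the weight $|z|^2+2(n+k)\log|z-y|$, gives $\sigma$ on $W$ such that
\[
\overline\partial\sigma=\overline\partial(\chi s),\qquad\int_W|\sigma|^2|z-y|^{-2(n+k)}dV<+\infty.
\]
Then $\chi s-\sigma\in\cH$. Near $y$, the vector $\iota(\sigma)$ is holomorphic and vanishes to order at least $k+1$. Thus $s\in\mathcal S_y+\mathfrak m_y^{k+1}\cO_y^q$ for every $k$, and $s\in\mathcal S_y$ by Krull's theorem. So $\sE_X(h)|_B=\mathcal S$.

$(c)\Rightarrow(a)$. We show that $\sE_X(h)^*=\sP_0$. A locally bounded section of $E^*$ pairs with $L^2$-sections to give locally square integrable functions, which are holomorphic across $A$. Hence $\sP_0\subset\sE_X(h)^*$.

Conversely, let $\xi$ be a section of $\sE_X(h)^*$ over $B$. By the closed graph theorem, the map $\cH\to\cO(B)$, $s\mapsto\langle\xi,s\rangle$, is continuous. By Theorem \ref{thm:OT} with $Y=W$, every unit vector of $E$ over $W$ is the value of an element of $\cH$ of norm at most a fixed constant. Therefore $|\xi|$ is locally bounded on $B$. This proves the equality. So $\sP_0$ is coherent, and Theorem \ref{thm:main} gives $(a)$ and $\sE_X(h)^{**}=\cF$.
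\end{proof}

\section{Examples and sharpness of the hypotheses}

In this section, we show that the hypotheses of Theorem \ref{thm:main} cannot be omitted, and that the extension need not be locally free.

\begin{example}[Lelong number one]\label{ex:lelong}
Let $X=\C^2$ with coordinates $(z,w)$, $A=\{0\}$ and $D=\{w=0\}\cap U$. Define
\[
\mathcal K=\{(f_1,f_2)\in\cO_U^2\mid f_2=e^{1/z}f_1\text{ on }D\}.
\]
This sheaf equals $\cO^2$ outside $D$, and near $D$ it has the frame $(1,e^{1/z})$, $(0,w)$. Let $E$ be the vector bundle with $\cO(E^*)=\mathcal K$, and put $|(f_1,f_2)|^2_{h^*}=|f_1|^2+|f_2|^2$. Then $h$ is Griffiths semi-positive, and $c_1(E,h)=[D]$ has finite mass near $0$.

A section of $\mathcal K$ on a punctured ball extends to a pair of holomorphic functions on the ball. Since $e^{1/z}$ is not meromorphic at $0$, both functions vanish on $D$. So such sections do not generate $\mathcal K$ at any point of $D$. It follows that neither $\mathcal K$ nor $\cO(E)$ has a coherent extension to $X$. Here $\sP_0(h)=\cO_X^2$ is coherent, in agreement with Theorem \ref{thm:prolong}, but it is larger than $\mathcal K$ along $D$.
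\end{example}

\begin{example}[Infinite mass, and indefinite curvature]
The Stein manifold $U=(\C^*)^2$ carries a topologically non-trivial holomorphic line bundle $L$, and $L$ has a smooth positive metric $h$. Algebraic line bundles on $U$ are trivial. So by GAGA, neither $L$ nor $L^*$ has a coherent extension to $X=\mathbb P^1\times\mathbb P^1$. Thus positivity alone is not sufficient.

The metric $h\oplus h^*$ on $L\oplus L^*$ has vanishing first Chern form. The sheaf $\sP_0(h\oplus h^*)$ is not coherent, since its direct summand $\sP_0(h)$ is not. Thus finite mass alone is not sufficient either.
\end{example}

\begin{example}[Non-analytic sets]
El Mir \cite{ElM84} extended Skoda's theorem to closed complete pluripolar sets. Theorem \ref{thm:main} does not extend in this way. Let
\[
A=\{0\}\cup\{1/k\mid k\in\mathbb Z\setminus\{0\}\}\subset\C,
\]
and give the trivial line bundle on $\C\setminus A$ the flat metric with $|1|_{h^*}=|\sin(\pi/z)|^{1/2}$. Suppose that $\xi\neq0$ is a bounded section of the dual bundle near $0$. Then $\log|\xi|$ extends to a subharmonic function whose Lelong number is at least $1/2$ at $1/k$ for all large $k$. This contradicts the local finiteness of its Riesz measure.
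\end{example}

\begin{example}[Failure of local freeness]\label{ex:free}
Let $\mathcal G$ be any reflexive sheaf on $X$ which is a quotient of $\cO_X^q$ and is locally free on $U$. Let $h$ be the quotient metric on $E=\mathcal G|_U$, which is smooth and Griffiths semi-positive. A locally bounded section of $E^*\subset\cO_U^q$ extends to a section of $\cO_X^q$ annihilating the kernel of $\cO_X^q\to\mathcal G$. Hence $\sP_0(h)=\mathcal G^*$ and $\cF=\mathcal G$.

For instance, we can take the cokernel of $(z_1,z_2,z_3):\cO\to\cO^3$ on $\C^3$, with $A=\{z_1=0\}$. The bundle $E^*$ then satisfies the hypotheses of Corollary \ref{cor:acc}, and its prolongation $\mathcal G^*$ is not locally free.
\end{example}

\end{document}
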